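\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbf{E}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\cost}{\mathsf{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\med}{med}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\im}{Im}

\title{Large Deviations of Volume Order for Exclusion Processes\\ and Growing Interfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Height functions on $\Z^d$ with bounded increments, evolving by single site moves with finite range rates, are studied under hyperbolic scaling. A full sample path large deviation principle (LDP) with speed $N^{d+1}$ is proved, without attractiveness or any knowledge of the invariant measures. The rate function is the space-time integral of a convex function of the growth speed and the slope, which is identified through a limit of Perron eigenvalues. For the totally asymmetric simple exclusion process this function is given in closed form, which closes the gap between the upper and lower bounds of Olla and Tsai. The proof uses a variational representation with an arbitrary filtration, in which independent copies of one control are spliced together by taking medians.

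\medskip\noindent{\bf AMS subject classifications:} Primary 60F10, 60K35; secondary 82C22, 93E20.

\noindent{\bf Keywords:} Large deviations, exclusion processes, interface growth, hyperbolic scaling, variational representations, Bethe ansatz.
\end{abstract}

\section{Introduction}

The totally asymmetric simple exclusion process (TASEP) can be described by a height function $H_t\colon\Z\to\Z$ whose increments are the occupation variables. Each height goes up by one at rate one, provided the increments stay in $\{0,1\}$. If $h^N(t,x)\doteq N^{-1}H_{Nt}(Nx)$ converges at time zero, then by \cite{Re} it converges at all times to the viscosity solution of
\begin{equation}\label{eq:HJ}
\partial_t h=\partial_xh\,(1-\partial_xh).
\end{equation}
Departures from \eqref{eq:HJ} come in two sizes. Growth can be slowed by blocking one site, which has probability $e^{-O(N)}$. To make it faster one must alter the clocks in a macroscopic region of space-time, which has probability of order $e^{-cN^2}$. This paper determines the probabilities of the second kind, for the TASEP and for a general class of interface dynamics in any dimension.

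Deviations of the first kind were studied by Jensen and Varadhan \cite{Je,Va}, and Quastel and Tsai \cite{QT} proved the full LDP for the TASEP at speed $N$. At speed $N^2$ the closest earlier work is that of Olla and Tsai \cite{OT}, who obtained functional upper and lower bounds. Both bounds integrate the Poisson cost of raising the jump rate to $\partial_th$. With $\rho=\partial_xh$, this cost is measured from $\min\{\rho,1-\rho\}$ in the upper bound and from $\rho(1-\rho)$ in the lower bound, so the two do not match. To our knowledge the full principle has remained open. Rate functions at speed $N^2$ are known for the height at one point in certain solvable models \cite{Jo,DLM}. For the TASEP on a finite ring, Derrida and Lebowitz \cite{DL} computed the long time large deviations of the current; see also \cite{DA}. For viscous conservation laws with small noise the analogous regime is treated in \cite{BBMN,Ma}. There are also variational principles for static random surfaces \cite{CKP,Sh,LT}. Among these, the five-vertex model of \cite{dGKW} is a discrete time relative of the TASEP.

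We prove three results. Theorem \ref{thm:LDP} is a full LDP with speed $N^{d+1}$ and rate function $\iint J(\partial_th,\nabla h)$. It applies to all finite range rates that are bounded above and below on the allowed moves, including non-attractive ones, and its proof does not use a hydrodynamic limit. Theorem \ref{thm:eig} shows that $J$ is determined by the current fluctuations on large tori. Theorem \ref{thm:TASEP} gives $J$ for the TASEP and shows that neither bound in \cite{OT} is sharp.

The method comes from the work of Budhiraja, Fan and Wu \cite{BFW} on Brownian particles with killing. They extend the formula of Bou\'e and Dupuis \cite{BD} so that controls may depend on an additional initial random variable and may be adapted to any filtration. This freedom lets them build the control for $n$ particles out of independent copies of one nearly optimal object. We use the same freedom for jump processes, with the copies attached to cubes of space-time instead of particles. For the upper bound, the restriction of a control to a small cube is again a control, in which the past and the exterior play the role of the additional randomness. For the lower bound, independent copies of a nearly optimal control on a cube are run on one probability space and clipped between two random barriers. The clipped process stays near the target path by construction, so no uniqueness theorem for a controlled equation is needed. In particular we never have to describe the optimal control, which is not a uniform acceleration of the clocks.

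Several other ideas are borrowed. Control representations for Poisson noise are developed in \cite{BDM}. Joining height functions by maxima and minima is standard for static surfaces \cite{CKP,Sh,LT}. The upper bound follows the blow-up method of Fonseca and M\"uller \cite{FM}. The eigenvalue computation for the TASEP is the Bethe ansatz of \cite{GS,DL,DA}; we include a proof because we need to know that it yields the Perron eigenvalue. Our arguments require that a move changes a single height, so exclusion processes with long jumps are not covered.

Section \ref{sec:model} describes the model and Section \ref{sec:LDP} states the results. The representation is stated in Section \ref{sec:rep} and proved in Section \ref{sec:pfrep}. Section \ref{sec:splice} contains the splicing construction, the properties of $J$ and a tightness estimate. The upper and lower bounds are proved in Sections \ref{sec:upper} and \ref{sec:lower}, and Section \ref{sec:rate} completes the proof of the LDP. Theorems \ref{thm:eig} and \ref{thm:TASEP} are proved in the appendices.

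\section{Model and notation}\label{sec:model}

Fix integers $d,K,R\ge1$, a time horizon $T<\infty$, and a set of signs $\Sigma$, equal to $\{+\}$ or $\{+,-\}$. Let $\Lambda$ be $\Z^d$ or a finite box in $\Z^d$. A \emph{height function} on $\Lambda$ is a map $H\colon\Lambda\to\Z$ with
\[
0\le H(i+e_k)-H(i)\le K\qquad\text{whenever } i,\,i+e_k\in\Lambda .
\]
The difference of two height functions is $K$-Lipschitz for the $\ell^1$ distance. Pointwise maxima and minima of height functions are height functions, and hence so is the pointwise median $\med(H^1,H^2,H^3)$.

The \emph{move} $(i,\sigma)$ changes $H(i)$ by $\sigma1$. It is \emph{allowed} if $\sigma\in\Sigma$ and the result is a height function. The \emph{neighborhood} of $i$ is $\{j:|j-i|_\infty\le R\}$. We are given rates $c_{i,\sigma}(H)$ with the following properties.

\smallskip\noindent(1) The rate $c_{i,\sigma}(H)$ is a function of $(H(i+j)-H(i))_{|j|_\infty\le R}$, and this function does not depend on $i$.

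\noindent(2) It is zero if the move is not allowed, and otherwise lies in $[\underline c,\bar c]$, where $0<\underline c\le\bar c<\infty$.

\smallskip
Let $H_t$ be the Markov process on $\Z^d$ with these rates, constructed as usual by thinning independent Poisson clocks of rate $\bar c$, one for each move. For $d=K=1$ the increments of $H$ form a nearest neighbor exclusion process, and $\partial_t h$ is its current to the left. The TASEP is the case $\Sigma=\{+\}$ with unit rates. The class also contains the partially asymmetric process and the speed change models of \cite{KLS}. With $K=2$ it contains, after a tilt, the restricted solid-on-solid model \cite{KK} in every dimension.

Let $\mathcal L$ be the space of Lipschitz functions on $\R^d$ with gradient in $[0,K]^d$ a.e., with the topology of locally uniform convergence. Let $\c D$ be as follows: $\cD\doteq D([0,T]:\mathcal L)$, with the Skorokhod topology. Set $h^N(t,x)\doteq N^{-1}H_{Nt}(Nx)$, using multilinear interpolation in $x$. The initial state is deterministic and depends on $N$, and we assume that $h^N(0)\to g$ in $\mathcal L$.

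We write $Dh\doteq(\partial_th,\nabla h)$. For a closed cube $B\subset\R^d$ let $\|h\|_B\doteq\sup_{[0,T]\times B}|h|$. For a finite box $\Lambda$, let $\Lambda^\circ$ be the set of \emph{interior} sites, whose neighborhood lies in $\Lambda$, and let $\partial\Lambda\doteq\Lambda\setminus\Lambda^\circ$. Finally,
\[
\ell(a|c)\doteq a\log(a/c)-a+c,\qquad \ell(0|0)\doteq0,\qquad \varphi(a)\doteq a\log^+a .
\]
Constants $C$ may change from line to line.

\section{Large deviation principle}\label{sec:LDP}

\subsection{Controlled processes}

Let $\Lambda$ be a finite box. A \emph{controlled process} on $[0,S]\times\Lambda$ is an adapted c\`adl\`ag process $H$ of height functions on $\Lambda$, defined on \emph{any} filtered probability space satisfying the usual conditions, such that:

\smallskip\noindent(1) $H$ changes by one allowed move at a time;

\noindent(2) the process counting the moves $(i,\sigma)$ is integrable and has a predictable intensity $a_{i,\sigma}(t)$.

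\smallskip\noindent The initial state may be random. The intensity vanishes a.e.\ where the move is not allowed. The \emph{cost density} at $i\in\Lambda^\circ$ and the \emph{cost} are
\[
\Gamma^H_i(t)\doteq\sum_{\sigma\in\Sigma}\ell\big(a_{i,\sigma}(t)\,|\,c_{i,\sigma}(H_{t-})\big),\qquad
\cost(H)\doteq\E\sum_{i\in\Lambda^\circ}\int_0^S\Gamma_i^H(t)\,dt .
\]
Since the filtration is arbitrary, the restriction of a controlled process to a smaller box and time interval is a controlled process. Adding an integer constant to $H$ does not change its cost.

\subsection{Rate function and statement of the LDP}

For $\xi=(v,p)\in\R\times[0,K]^d$ and $\eta>0$, consider controlled processes on $[0,n]\times\{0,\dots,n-1\}^d$ such that
\begin{equation}\label{eq:tube}
\P\Big(\sup_{t,i}|H_t(i)-vt-p\cdot i|>\eta n\Big)\le\eta .
\end{equation}
With the infimum taken over these processes, and $\inf\emptyset=\infty$, define
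\begin{equation}\label{eq:J}
J_\eta(\xi)\doteq\liminf_{n\to\infty}n^{-d-1}\inf\cost(H),\qquad J(\xi)\doteq\sup_{\eta>0}J_\eta(\xi).
\end{equation}
For a continuous $h\in\cD$ and a closed cube $B$, let
\[
I_B(h)\doteq\int_0^T\!\!\int_BJ(\partial_th,\nabla h)\,dx\,dt
\]
if the weak derivative $\partial_th$ belongs to $L^1([0,T]\times B)$, and $I_B(h)\doteq\infty$ otherwise. Set $I(h)\doteq\sup_BI_B(h)$ if $h$ is continuous and $h(0)=g$, and $I(h)\doteq\infty$ for all other $h\in\cD$.

\begin{theorem}\label{thm:LDP}
The function $J$ is convex and lower semicontinuous, and $I$ has compact level sets. The sequence $\{h^N\}$ satisfies the LDP in $\cD$ with speed $N^{d+1}$ and rate function $I$.
\end{theorem}

We will see that $J(0,p)=0$ for all $p$, and that $J(v,p)=\infty$ if $v\ne0$ and $p$ lies on the boundary of $[0,K]^d$. The next theorem identifies $J$ for the remaining slopes.

For $L>2R$ and $q\in\Z^d\cap[0,KL]^d$, consider the height functions with $H(i+Le_k)=H(i)+q_k$ for all $i$ and $k$. They evolve on the torus $(\Z/L\Z)^d$ with the rates $c_{i,\sigma}$, each move being repeated periodically. Modulo additive constants there are finitely many states. Let $\mu_{L,q}(\gamma)$ be the largest real eigenvalue of the matrix
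\[
\mathcal G_\gamma u(H)\doteq\sum_{i\in(\Z/L\Z)^d}\ \sum_{\sigma\in\Sigma}c_{i,\sigma}(H)\big[e^{\sigma\gamma}u(H^{i,\sigma})-u(H)\big],
\]
where $H^{i,\sigma}$ is the result of the move $(i,\sigma)$.

\begin{theorem}\label{thm:eig}
Let $L\to\infty$ and $q/L\to p\in(0,K)^d$. Then $\lambda(\gamma,p)\doteq\lim L^{-d}\mu_{L,q}(\gamma)$ exists for every $\gamma\in\R$, and
\[
J(v,p)=\sup_{\gamma\in\R}\{\gamma v-\lambda(\gamma,p)\}.
\]
\end{theorem}

For $\rho\in(0,1)$ and $\theta\in(0,\pi)$ put
\[
v_\rho(\theta)\doteq\frac{\sin(\rho\theta)\sin((1-\rho)\theta)}{\theta\sin\theta},\qquad
s_\rho(\theta)\doteq\log\frac{\sin^\rho(\rho\theta)\,\sin^{1-\rho}((1-\rho)\theta)}{\sin\theta}.
\]

\begin{theorem}\label{thm:TASEP}
The map $v_\rho$ is an increasing bijection from $(0,\pi)$ onto $(\rho(1-\rho),\infty)$. For the TASEP, $J(v,\rho)=\infty$ if $v<0$, $J(v,\rho)=0$ if $0\le v\le\rho(1-\rho)$, and
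\[
J(v,\rho)=\frac v\pi\int_0^\theta\big(s_\rho(\theta)-s_\rho(u)\big)\,du-\frac\theta\pi\big(v-\rho(1-\rho)\big)\qquad\text{if } v=v_\rho(\theta).
\]
\end{theorem}

\begin{remark}
Expanding at $\theta=0$ gives
\[
J(v,\rho)\sim\frac{2\sqrt3}{5\pi}\,\frac{(v-\rho(1-\rho))^{5/2}}{\rho^2(1-\rho)^2}\qquad\text{as }v\downarrow\rho(1-\rho),
\]
in agreement with the tail found in \cite{DL}. The integrand in the upper bound of \cite{OT} vanishes on a larger set, and the one in the lower bound is quadratic at the threshold. Both therefore differ from $J$.
\end{remark}

If $h$ is continuous, the sets $\{h':\|h'-h\|_B<\delta\}$ form a base of neighborhoods of $h$ in $\cD$. Theorem \ref{thm:LDP} will follow from a tightness estimate and two local bounds, valid for every continuous $h\in\cD$ and every closed cube $B$. Section \ref{sec:upper} proves the \emph{upper bound}
\begin{equation}\label{eq:upper}
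\lim_{\delta\downarrow0}\limsup_{N\to\infty}N^{-d-1}\log\P(\|h^N-h\|_B<\delta)\le-I_B(h),
\end{equation}
and Section \ref{sec:lower} proves the \emph{lower bound}
\begin{equation}\label{eq:lower}
\liminf_{N\to\infty}N^{-d-1}\log\P(\|h^N-h\|_B<\delta)\ge-I(h)\qquad\text{for all }\delta>0.
\end{equation}

\section{A variational representation formula}\label{sec:rep}

Let $Z$ be a Markov chain on a countable set, observed on $[0,S]$, with initial law $\nu$. Suppose that its transitions are labelled by a finite set of moves $m$, with bounded rates $r_m(z)$. A \emph{version} of $Z$ is an adapted process $\bar Z$ on any filtered probability space which makes one of these moves at a time, and whose move counts are integrable with predictable intensities $a_m$. Write $\Pi$ for the law of $\bar Z_0$ and $\Ent$ for relative entropy. Part (a) below is the counterpart for jump processes of the representation in \cite[Section 4]{BFW}.

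\begin{proposition}\label{prop:rep}
{\rm(a)} For every bounded measurable function $F$ of the path,
\[
-\log\E e^{-F(Z)}=\min_{\bar Z}\Big\{\Ent(\Pi|\nu)+\E\Big[\int_0^S\sum_m\ell\big(a_m(t)|r_m(\bar Z_{t-})\big)\,dt+F(\bar Z)\Big]\Big\}.
\]
{\rm(b)} Suppose that $\Pi=\nu$, that $a_m(t)\le r_m(\bar Z_{t-})$ for all $m$, and that $\sum_m(r_m(\bar Z_{t-})-a_m(t))\le\beta$. Then $\P(\bar Z\in A)\le e^{\beta S}\,\P(Z\in A)$ for every measurable $A$.
\end{proposition}

Take $F=k\mathbf 1_{A^c}$ in (a) and let $k\to\infty$. We obtain, for any version with $\Pi=\nu$ and $\bar Z\in A$ a.s.,
\begin{equation}\label{eq:force}
\log\P(Z\in A)\ge-\E\int_0^S\sum_m\ell\big(a_m(t)|r_m(\bar Z_{t-})\big)\,dt .
\end{equation}

\section{Splicing of controls and tightness properties}\label{sec:splice}

The first lemma bounds the cost of a process that borrows its moves from other processes.

\begin{lemma}\label{lem:splice}
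Let $H$ be a controlled process, and let $Y_i$ be integrable counting processes on the same filtered space, with intensities $b_i$. Let $H'$ be an adapted c\`adl\`ag process of height functions that changes by one allowed move at a time. Suppose that $H'$ makes the move $(i,\sigma)$ only at times when $H$ makes this move or $Y_i$ jumps. Then $H'$ is a controlled process, and for every $\eps>0$,
\begin{equation}\label{eq:splice}
\Gamma^{H'}_i\le(1+\eps)\Gamma^H_i+C_\eps\big(1+\varphi(b_i)\big)\qquad\text{a.e.}
\end{equation}
If $H'$ moves at $i$ only when $Y_i$ jumps, the term with $\Gamma_i^H$ can be omitted. Moreover $\Gamma^{H'}_i=\Gamma^H_i$ a.e.\ on any predictable set on which $H'_{t-}-H_{t-}$ is constant on the neighborhood of $i$ and the two processes have the same jumps at $i$.
\end{lemma}

\begin{proof}
The counting measure of the moves $(i,\sigma)$ of $H'$ is dominated by the sum of the one for $H$ and that of $Y_i$. The same then holds for the compensators, so $H'$ has intensities $a'_{i,\sigma}\le a_{i,\sigma}+b_i$.

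If $c\in[\underline c,\bar c]$ or $a=c=0$, then $|\ell(a|c)-\varphi(a)|\le C(1+a)$. By convexity,
\[
\varphi(a+b)\le\tfrac12\varphi(2a)+\tfrac12\varphi(2b)\le\varphi(a)+\varphi(b)+(a+b)\log2 .
\]
Since $\varphi$ is increasing and $a\le\eps\varphi(a)+C_\eps$, these estimates give \eqref{eq:splice}, and also its variant with $a_{i,\sigma}$ replaced by $0$. On the predictable set in the last assertion, the two processes have the same rates and the same compensators at $i$.
\end{proof}

We will use two elementary controls.

\medskip\noindent\emph{Jammed processes.} Given an initial state on $\Lambda$ and an integer $M\ge1$, forbid all moves on $\partial\Lambda\cup M\Z^d$, and let the other sites move with the rates $c_{i,\sigma}$. Every site is within $\ell^1$ distance $dM$ of a frozen site. Hence
\begin{equation}\label{eq:jam}
\sup_{t,i}|H_t(i)-H_0(i)|\le KdM,\qquad \cost(H)\le2\bar c\,S\,|\Lambda\cap M\Z^d| .
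\end{equation}

\medskip\noindent\emph{Scheduled processes.} Let $1/\delta$ be a positive integer and put $\tau=\delta^2$. A Lipschitz function $\Phi(t,x)$ is \emph{$\delta$-regular} if $\nabla\Phi\in[\delta,K-\delta]^d$, $|\partial_t\Phi|\le1/\delta$, and $\partial_t\Phi\ge0$ in case $\Sigma=\{+\}$. A \emph{schedule} consists of independent uniform points, one in each interval $[m\tau,(m+1)\tau)$ for each site $i$. Let $Y_i$ count the points of site $i$, and define
\[
G_\Phi(t,i)\doteq\big\lfloor\Phi(\tau Y_i(t),i)\big\rfloor .
\]
At any time, the numbers $\tau Y_i(t)$ are within $\tau$ of $t$ and of each other. Changing the time by $\tau$ changes $\Phi$ by at most $\delta$. Thus $G_\Phi(t,\cdot)$ is a height function, it changes by single allowed moves at the points of the schedule, and $|G_\Phi-\Phi|\le2$.

In the interval $[m\tau,(m+1)\tau)$ the intensity $b_i(t)$ of $Y_i$ equals $((m+1)\tau-t)^{-1}$ until the point occurs, and zero afterwards. Hence $\E\varphi(b_i(t))=-\tau^{-1}\log((m+1)\tau-t)$, and
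\begin{equation}\label{eq:sched}
\E\int_k^{k+1}\big(1+\varphi(b_i(t))\big)\,dt\le C_\delta\qquad\text{for every integer }k\ge0 .
\end{equation}

Let $\cO$ be the open convex set $\R\times(0,K)^d$ if $\Sigma=\{+,-\}$, and $(0,\infty)\times(0,K)^d$ if $\Sigma=\{+\}$. Applying Lemma \ref{lem:splice} and \eqref{eq:sched} to $G_\Phi$ with $\Phi$ linear shows that $J$ is finite on $\cO$. The following proposition is the main step of the lower bound.

\begin{proposition}\label{prop:real}
Let $B$ be a closed cube. Let $\phi$ be a continuous function on $[0,T]\times B$ that is affine on each of finitely many polyhedral pieces, with $D\phi\in\cO$. For each $\eps>0$ there are controlled processes $\tilde H^N$ on $[0,NT]\times(NB\cap\Z^d)$ and a constant $C$ such that, a.s.\ for all $N$,
\[
\sup_{t,i}\big|\tilde H^N_t(i)-N\phi(t/N,i/N)\big|\le C,
\]
and $\limsup_N N^{-d-1}\cost(\tilde H^N)\le I_B(\phi)+\eps$.
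\end{proposition}

\begin{proof}
Put $\Phi(t,x)=N\phi(t/N,x/N)$, continued as a constant in $t$ after time $NT$. Choose $\delta$, with $1/\delta$ an integer, so small that for every gradient $\xi$ of $\phi$ the closed ball of radius $2\delta$ about $\xi$ lies in $\cO$, and $|\xi|+\delta\le1/\delta$. Fix $\eta\in(0,1)$. For each piece, with gradient $\xi$, use \eqref{eq:J} to choose $n\ge1/\eta$ and a process $H^\xi$ satisfying \eqref{eq:tube} with
\[
\cost(H^\xi)\le(J(\xi)+\eta)\,n^{d+1}.
\]

Consider the cubes $Q=z+[0,n]^{d+1}$, $z\in n\Z^{d+1}$, that lie in the piece dilated by $N$. Taken over all the pieces, they leave a volume $O(N^d)$ uncovered. To each $Q$ attach an independent copy $H^Q$ of $H^\xi$, translated by $z$ and raised by the integer nearest to $\Phi(z)$. Run these copies and an independent schedule on one probability space, with their joint filtration. By independence the intensities are unchanged, and a.s.\ no two of the processes jump at the same time.

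Let $\chi\doteq(\operatorname{dist}(\cdot,\partial Q)-R-2)^+$ on each cube $Q$, and $\chi\doteq0$ elsewhere. The functions $\Phi^\pm\doteq\Phi\pm\delta\chi$ are $\delta$-regular. Using the same schedule throughout, define
\[
\tilde H^N\doteq\med\big(G_{\Phi^-},H^Q,G_{\Phi^+}\big)\ \text{ where $H^Q$ is defined},\qquad\tilde H^N\doteq G_\Phi\ \text{ elsewhere}.
\]
Near $\partial Q$ both barriers $G_{\Phi^\pm}$ equal $G_\Phi$, and therefore so does $\tilde H^N$. Thus $\tilde H^N$ is a height function at all times, and it does not jump when a copy starts or ends. At any time the three arguments of the median change at one site at most, each by at most one. Hence $\tilde H^N$ changes by single allowed moves, each of which is a move of some $H^Q$ or occurs at a point of the schedule. At sites that are not interior to the box of $H^Q$, only the second case occurs. Since $\tilde H^N$ lies between the barriers, it stays within $2+\delta\max n$ of $\Phi$.

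We now estimate the cost in $Q$. Call the part of $Q$ within distance $\eta n/\delta+C_\delta$ of $\partial Q$ its \emph{shell}, where $C_\delta$ is large. Take $(t,i)$ outside the shell, and suppose that $|H^Q-\Phi|\le\eta n+1$ at all times before $t$. Then on the neighborhood of $i$ the process $H^Q$ is at distance at least $3$ from both barriers and lies between them. By Lemma \ref{lem:splice}, $\tilde H^N$ and $H^Q$ have the same cost density there. Everywhere else we use \eqref{eq:splice}.

The shell has volume at most $C_\delta\eta n^{d+1}$. The event that $|H^Q-\Phi|$ ever exceeds $\eta n+1$ has probability at most $\eta$, and it is independent of the schedule. By \eqref{eq:sched}, for any $\eps'>0$ the expected cost in $Q$ is at most
\[
\big[(1+\eps')(J(\xi)+\eta)+C_{\eps',\delta}\,\eta\big]\,n^{d+1}.
\]
The uncovered region costs $O(N^d)$, again by \eqref{eq:sched}. The result follows by summing over the cubes and choosing first $\eps'$ and then $\eta$ small.
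\end{proof}

Set $\mathsf m(p)\doteq\min_k\min\{p_k,K-p_k\}$.

\begin{proposition}\label{prop:J}
{\rm(a)} $J$ is lower semicontinuous and $J(0,p)=0$. If $\Sigma=\{+\}$, then $J(v,p)=\infty$ for $v<0$.

\noindent{\rm(b)} For every $\gamma>0$, $\ \gamma|v|\le J(v,p)+\bar c\,(e^\gamma-1)\,\mathsf m(p)$.

\noindent{\rm(c)} $J$ is convex on $\R\times[0,K]^d$ and continuous on $\cO$. For $p\in(0,K)^d$, $J(v,p)\to0$ as $v\downarrow0$.
\end{proposition}

\begin{proof}
(a) If $\xi'$ is close enough to $\xi$, then $J_{2\eta}(\xi)\le J_\eta(\xi')\le J(\xi')$. This gives lower semicontinuity. The jammed process started from $\lfloor p\cdot i\rfloor$, with $M=\lfloor\sqrt n\rfloor$, shows that $J(0,p)=0$. If $\Sigma=\{+\}$ and $v<0$, no process satisfies \eqref{eq:tube} for small $\eta$.

(b) Let $v\ne0$ have sign $\sigma$, and let $H$ satisfy \eqref{eq:tube}. The expected number of moves of sign $\sigma$ at interior sites is at least $(1-\eta)(|v|-2\eta)n(n-2R)^d$. If such a move is allowed at $i$, then for each $k$ one of the two increments at $i$ in direction $k$ is at least $1$, and the other is at most $K-1$. Which increment plays which role is determined by $\sigma$. Sum the increments, or $K$ minus the increments, along lines in direction $k$. Outside the exceptional event in \eqref{eq:tube}, this shows that at most $(\mathsf m(p)+2\eta)n^d$ such moves are allowed at any time. Now integrate the inequality
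\begin{equation}\label{eq:young}
\gamma a\le\ell(a|c)+c\,(e^\gamma-1)
\end{equation}
over time and the interior sites, and take expectations. Letting $n\to\infty$ and then $\eta\to0$ gives (b).

(c) Let $\xi=\alpha\xi_1+(1-\alpha)\xi_2$ with $\xi_1,\xi_2\in\cO$. On the unit cube, the linear function with gradient $\xi$ is a uniform limit of piecewise affine functions whose gradients alternate between $\xi_1$ and $\xi_2$. The alternation takes place on slabs orthogonal to $\xi_1-\xi_2$, with volume fractions tending to $\alpha$ and $1-\alpha$. Proposition \ref{prop:real}, applied with $T=1$, gives $J(\xi)\le\alpha J(\xi_1)+(1-\alpha)J(\xi_2)$. So $J$ is convex and finite on $\cO$, and hence continuous there.

If $\Sigma=\{+,-\}$, the last assertion follows from continuity. Suppose $\Sigma=\{+\}$ and $0<v<1$. Fix $M$ and an integer $k>KdM$, and start from $\lfloor p\cdot i\rfloor$. Run a jammed process for a time $k(1-v)/v$, ending in a state $H^*$. Then, for a time $k$, follow $\max\{H^*,G_\Phi\}$, where $\Phi(t,x)=t+p\cdot x$ and the schedule is started afresh. By \eqref{eq:jam} the final state is $\lfloor p\cdot i\rfloor+k$. Repeating this cycle gives a process that stays within a bounded distance of $vt+p\cdot i$. By \eqref{eq:jam} and \eqref{eq:sched}, $J(v,p)\le2\bar cM^{-d}+C_pv$. Since $M$ is arbitrary, $J(v,p)\le C_pv$.

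By (a) and (b), every point outside $\cO$ at which $J$ is finite has the form $(0,p)$. We have shown that each such point is a limit of points of $\cO$ along which $J$ tends to $0=J(0,p)$. Convexity on $\cO$ and lower semicontinuity now give convexity on $\R\times[0,K]^d$.
\end{proof}

\begin{lemma}\label{lem:tight}
For each $M<\infty$ there is a compact set $\cK_M\subset\cD$ of continuous paths such that, for every open $U\supset\cK_M$,
\[
\limsup_{N\to\infty}N^{-d-1}\log\P(h^N\notin U)\le-M .
\]
\end{lemma}

\begin{proof}
Fix $\eps\in(0,1)$, $r>0$ and a cube $B$. Cover $B$ by finitely many cubes of side $\eps'=\eps/(2Kd)$. Suppose that $|h^N(t,x)-h^N(s,x)|>\eps$ for some $x\in B$ and $|t-s|\le r$. By the Lipschitz bound, every site in the dilate of one of these cubes moves at least $\eps N/2$ times during one of the intervals $[lrN,(l+2)rN]$. The number of clock rings in such a region is Poisson, with mean at most $(4\bar cr+o(1))\eps'^dN^{d+1}$. For small $r$ the event therefore has probability at most
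\[
\exp\big\{-N^{d+1}\big(\eps'^d\,\ell(\eps/2\,|\,4\bar cr)-o(1)\big)\big\}.
\]
Note that $\ell(\eps/2\,|\,4\bar cr)\to\infty$ as $r\to0$.

For $k\ge2$ choose $r_k$ so that the exponential rate is at least $M$ when $\eps=1/k$ and $B=[-k,k]^d$. Let $\cK_M$ consist of the paths with $h(0)=g$ that obey all the corresponding oscillation bounds. It is compact by the Arzel\`a--Ascoli theorem. Consider a sequence in $\cD$ whose initial values tend to $g$ and whose $k$th term obeys the bounds with index at most $k$. By the same theorem it has a subsequence converging to a point of $\cK_M$. Hence there is a $k$ such that, for large $N$, $h^N\in U$ whenever the bounds with index at most $k$ hold.
\end{proof}

\section{Upper bound}\label{sec:upper}

We prove \eqref{eq:upper}. Suppose that its left side equals $-\beta>-\infty$, and let $\Lambda=NB\cap\Z^d$.

\medskip\noindent\emph{Step 1. Choice of controls.}
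Let $Z$ be the chain on height functions on $\Lambda$ in which the interior sites move with the rates $c_{i,\sigma}$, and each allowed move on $\partial\Lambda$ has rate $\bar c$. Give it the initial law of $H|_\Lambda$. The process $H|_\Lambda$ is a version of $Z$ whose intensities equal those of $Z$ on $\Lambda^\circ$ and are no larger on $\partial\Lambda$. This is the only property of $H$ that we use. By Proposition \ref{prop:rep}(b), replacing $H|_\Lambda$ by $Z$ decreases probabilities by at most a factor $e^{O(N^d)}$.

Let $A_k$ be the set of paths on $\Lambda$ with $\sup_{t\le T,\,i\in\Lambda}|N^{-1}Z_{Nt}(i)-h(t,i/N)|<1/k$. For each $k$ there is $N=N_k\ge k$ with $\log\P(Z\in A_k)\ge-N^{d+1}(\beta+1/k)$. Apply Proposition \ref{prop:rep}(a) with $F=kN^{d+1}\mathbf 1_{A_k^c}$. Discarding nonnegative terms, the minimizer $\bar H^N$ satisfies
\[
N^{-d-1}\cost(\bar H^N)+k\,\P(\bar H^N\notin A_k)\le\beta+1/k .
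\]
So along $N=N_k$ the rescaled processes converge to $h$, uniformly on $[0,T]\times B$ and in probability. Define measures on $[0,T]\times B$ by
\[
\kappa_N(A)\doteq N^{-d-1}\,\E\sum_{i\in\Lambda^\circ}\int_0^{NT}\mathbf 1_A(t/N,i/N)\,\Gamma_i^{\bar H^N}(t)\,dt .
\]
Along a further subsequence, $\kappa_N$ converges weakly to a measure $\kappa$ of mass at most $\beta$.

\medskip\noindent\emph{Step 2. The time derivative is integrable.}
Let $\psi$ be a $C^1$ function with compact support in the interior of $[0,T]\times B$. Summation by parts shows that
\[
-N^{-d-1}\sum\sigma\,\psi(t/N,i/N)\longrightarrow\int h\,\partial_t\psi\quad\text{in probability},
\]
where the sum runs over the moves $(i,\sigma)$ of $\bar H^N$ and their times $t$. By Fatou's lemma and \eqref{eq:young}, for every $\gamma>0$,
\[
\Big|\int h\,\partial_t\psi\Big|\le\gamma^{-1}\int|\psi|\,d\kappa+2\bar c\,\gamma^{-1}e^\gamma\int|\psi|\,dx\,dt .
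\]
Thus $\partial_th$ is a finite measure, and its singular part is dominated by $\kappa/\gamma$ for every $\gamma$. Hence $\partial_th\in L^1([0,T]\times B)$.

\medskip\noindent\emph{Step 3. Blow-up.}
Let $z$ be an interior Lebesgue point of $Dh$, and put $\xi=Dh(z)$ and $Q_r=z+[0,r]^{d+1}$. Assume also that $r^{-d-1}\kappa(Q_r)$ converges to the density $\kappa'(z)$ of the absolutely continuous part of $\kappa$. Almost every $z$ has these properties. On $[0,1]^{d+1}$ set
\[
f_r(y)\doteq r^{-1}\big(h(z+ry)-h(z)\big)-\xi\cdot y .
\]
Then $Df_r\to0$ in $L^1$, and the functions $f_r$ are uniformly Lipschitz in space. The average of $f_r$ over a spatial cube of side $\alpha$ varies in time by at most $\alpha^{-d}\|\partial_tf_r\|_{L^1}$. So the oscillation of $f_r$ in time tends to zero, uniformly in space. There are also time slices on which $\nabla f_r\to0$ in $L^1$, and on these the oscillation in space tends to zero. As $f_r(0)=0$, we conclude that $f_r\to0$ uniformly.

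Fix $\eta>0$, and take $r$ so small that $|f_r|\le\eta/2$. Restrict $\bar H^N$ to a lattice cube of side $n=\lfloor rN\rfloor-1$ inside $NQ_r$. After a translation and the addition of an integer, this restriction is a controlled process satisfying \eqref{eq:tube} for all large $N$ in our subsequence. Since $Q_r$ is closed,
\[
J_\eta(\xi)\le r^{-d-1}\limsup_N\kappa_N(Q_r)\le r^{-d-1}\kappa(Q_r).
\]
Letting $r\to0$ and then $\eta\to0$ gives $J(Dh(z))\le\kappa'(z)$. Integrating over $z$, we get $I_B(h)\le\beta$. \qed

\section{Lower bound}\label{sec:lower}

We prove \eqref{eq:lower}, and may assume that $I(h)<\infty$. The first task is to confine the deviation to a bounded region.

\begin{lemma}\label{lem:compact}
If $I(h)<\infty$, then $h$ is a locally uniform limit of paths $\hat h$ such that $I(\hat h)\le I(h)$ and $\hat h(t,x)=g(x)$ for all $t$ and all $x$ outside a bounded set.
\end{lemma}

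\begin{proof}
Let $w^+(x)=g(0)+K\sum_kx_k^+$ and $w^-(x)=g(0)-K\sum_kx_k^-$. These functions belong to $\mathcal L$, and $w^-\le g\le w^+$. For $\eps\in(0,1)$ put
\[
\phi^\pm\doteq(1-\eps)h+\eps w^\pm\pm\eps,\qquad \hat h\doteq\med(\phi^-,g,\phi^+).
\]
Then $\hat h(0)=g$, and $\hat h\to h$ locally uniformly as $\eps\to0$. Almost everywhere, $D\hat h$ equals one of $D\phi^+$, $D\phi^-$ and $(0,\nabla g)$. Since $J$ is convex and vanishes when $v=0$, we have $J(D\hat h)\le J(Dh)$. It remains to show that $\phi^-<g<\phi^+$ for all large $|x|$. We treat $\phi^+$ using $u\doteq w^+-h$. The argument for $\phi^-$ is the same with $u=h-w^-$.

The function $u_0\doteq u(0,\cdot)$ is nonnegative, and it does not decrease when a coordinate of $x$ moves away from $0$. Let $e$ be one of the vectors $\pm e_k$. On $\{x\cdot e>0\}$ the derivative $\partial_eu$ equals $\partial_kh$ or $K-\partial_kh$. By Proposition \ref{prop:J}(b) with $\gamma=1$,
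\[
\partial_tu-2\bar c\,\partial_eu\le J(Dh)\qquad\text{a.e.\ on }\{x\cdot e>0\}.
\]
Integrate this along the segments $s\mapsto(s,y+2\bar c(t-s)e)$, $0\le s\le t$, and average over $y$ in a cube of side $\alpha$ about $x$. The averaging causes an error of at most $C\alpha$. For fixed $\alpha$ the contribution of $J(Dh)$ tends to zero as $|x|\to\infty$, because $J(Dh)$ is integrable. With $a\doteq2\bar cT$ we obtain, uniformly in $t$,
\begin{equation}\label{eq:far}
u(t,x)\le u_0(x+ae)+o(1)\qquad\text{as }x\cdot e\to\infty .
\end{equation}

Suppose that $\phi^+(t_m,x^m)\le g(x^m)$ along a sequence with $|x^m|\to\infty$. Passing to a subsequence, we may assume that each coordinate of $x^m$ either converges, or has constant sign and grows in absolute value by at least $a$ at each step. Choose $e$ with $x^m\cdot e\to\infty$. Since $\phi^+-g=u_0-(1-\eps)u+\eps$, \eqref{eq:far} gives
\[
u_0(x^m)+\eps\le(1-\eps)\,u_0(x^m+ae)+o(1).
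\]
Because $u_0(x^m+ae)\le u_0(x^m)+Ka$, the sequence $u_0(x^m)$ is bounded. On the other hand, monotonicity gives
\[
u_0(x^{m+1})\ge u_0(x^m+ae)-o(1)\ge u_0(x^m)+\eps-o(1),
\]
so $u_0(x^m)\to\infty$. This is a contradiction.
\end{proof}

By the lemma we may assume that $h=g$ outside a bounded set. Enlarge $B$ so that its interior contains the closure of this set and the original cube. Fix $\delta,\eps>0$.

\medskip\noindent\emph{Step 1. Approximation.}
Extend $h$ as a constant in time for $t<0$ and for $t>T$, and mollify it in $(t,x)$. By Jensen's inequality and Proposition \ref{prop:J}(a), the integral of $J(Dh)$ does not increase. Next take a convex combination, with a small weight, with a linear function whose gradient lies in $\cO$. The result is smooth, and on $[0,T]\times B$ its gradient lies in a compact subset of $\cO$. Finally, interpolate linearly on a fine regular triangulation. Since $J$ is convex, and continuous on $\cO$, we obtain a function $\phi$ as in Proposition \ref{prop:real} with
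\[
\|\phi-h\|_B\le\delta/8,\qquad I_B(\phi)\le I(h)+\eps .
\]
Let $\tilde H^N$ be the processes given by that proposition, on $\Lambda=NB\cap\Z^d$.

\medskip\noindent\emph{Step 2. Matching the initial and boundary values.}
Let $H^{\rm jam}$ be an independent jammed process on $\Lambda$, started from the given initial state $H_0$, with $M=\lfloor\sqrt N\rfloor$. By \eqref{eq:jam} it stays within $o(N)$ of $Ng(\cdot/N)$, and its cost is $o(N^{d+1})$. Choose $\delta'\in(\delta/4,\delta/2)$ such that the set $\{|\phi-g|=\delta'\}$ is Lebesgue null. With $m=\lfloor\delta'N\rfloor$, define
\[
H'\doteq\med\big(\tilde H^N-m,\ H^{\rm jam},\ \tilde H^N+m\big).
\]
At time zero and near $\partial B$ we have $|\phi-g|\le\delta/8$. So for large $N$ the process $H'$ starts from $H_0$ and never moves on $\partial\Lambda$. Its rescaled path stays within $3\delta/4$ of $h$ at all sites of $\Lambda$.

Lemma \ref{lem:splice} applies with $H=\tilde H^N$ and with $Y_i$ counting the moves of $H^{\rm jam}$ at $i$, so that $b_i\le2\bar c$. Fix $\eta>0$. Outside the set $E_\eta\doteq\{\,|\,|\phi-g|-\delta'|\le\eta\}$, and for large $N$, the process $H'$ coincides locally with one of $H^{\rm jam}$ and $\tilde H^N\pm m$, and has the same cost density. On $E_\eta$ we use \eqref{eq:splice}. This gives
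\[
\limsup_{N\to\infty}N^{-d-1}\cost(H')\le(1+\eps)\big(I(h)+2\eps\big)+C_\eps|E_\eta| ,
\]
and $|E_\eta|\to0$ as $\eta\to0$.

\medskip\noindent\emph{Step 3. Conclusion.}
With probability $e^{-O(N^d)}$, no clock on $\partial\Lambda$ rings before time $NT$. Conditionally on this event, $H|_\Lambda$ is the chain in which $\partial\Lambda$ is frozen and $\Lambda^\circ$ moves with the rates $c_{i,\sigma}$. The process $H'$ is a version of that chain with the same initial state. By \eqref{eq:force}, the left side of \eqref{eq:lower}, for the original cube, is at least $-(1+\eps)(I(h)+2\eps)$. Since $\eps$ is arbitrary, \eqref{eq:lower} follows. \qed

\section{$I$ is a rate function}\label{sec:rate}

Let $h$ be continuous. If $h(0)\ne g$, small neighborhoods of $h$ have probability zero for large $N$. Together with \eqref{eq:upper} and \eqref{eq:lower}, this shows that
\begin{equation}\label{eq:local}
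-I(h)=\inf_U\liminf_{N\to\infty}N^{-d-1}\log\P(h^N\in U)=\inf_U\limsup_{N\to\infty}N^{-d-1}\log\P(h^N\in U),
\end{equation}
where $U$ ranges over the open neighborhoods of $h$. In particular $I$ is lower semicontinuous on the set of continuous paths.

If $h$ is continuous and $h\notin\cK_{M+1}$, then $h$ and $\cK_{M+1}$ have disjoint neighborhoods. Lemma \ref{lem:tight} and \eqref{eq:local} then give $I(h)\ge M+1$. So $\{I\le M\}$ is a closed subset of $\cK_{M+1}$, and is compact.

The large deviation lower bound for open sets is contained in \eqref{eq:local}. Let $F$ be closed and let $\beta<\inf_FI$. By \eqref{eq:local}, $F\cap\cK_M$ is covered by finitely many open sets, each of probability at most $e^{-\beta N^{d+1}}$ for large $N$. The union of these sets with $F^c$ is an open set containing $\cK_M$. By Lemma \ref{lem:tight},
\[
\limsup_{N\to\infty}N^{-d-1}\log\P(h^N\in F)\le-\min\{\beta,M\}.
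\]
Since $\beta$ and $M$ are arbitrary, this and Proposition \ref{prop:J} prove Theorem \ref{thm:LDP}. \qed

\section{Proof of Proposition \ref{prop:rep}}\label{sec:pfrep}

Let $G$ be a bounded nonnegative measurable function of the path. Given a path up to time $t$, let $M(t)$ be the expectation of $G$ when the path is continued by the chain $Z$. Let $M_m(t)$ be the same expectation after appending the move $m$ at time $t$ to the path on $[0,t)$. Condition on the first jump after time $t$. This shows that, between the jumps of the given path, $M$ is Lipschitz in $t$ and
\[
\dot M=-\sum_mr_m(M_m-M)\qquad\text{a.e.}
\]
When the path makes the move $m$, the value of $M$ changes to $M_m$. At time $S$ we have $M=G$. These are statements about individual paths, so they hold along any version $\bar Z$, whatever its filtration.

(a) Take $G=e^{-F}$, and set $V=-\log M$ and $\Delta_m(t)=-\log M_m(t)-V(t-)$. The processes $\Delta_m$ are bounded and predictable, and $\dot V=\sum_mr_m(e^{-\Delta_m}-1)$ between jumps. Compensating the jumps, we get
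\[
\E F(\bar Z)-\E V(0)=\E\int_0^S\sum_m\big[r_m(e^{-\Delta_m}-1)+a_m\Delta_m\big]\,dt .
\]
Since $\ell(a|r)+r(e^{-\Delta}-1)+a\Delta=\ell(a|re^{-\Delta})$, it follows that
\[
\E\Big[\int_0^S\sum_m\ell(a_m|r_m)\,dt+F(\bar Z)\Big]=\int V(0)\,d\Pi+\E\int_0^S\sum_m\ell(a_m|r_me^{-\Delta_m})\,dt .
\]
The last term is nonnegative. It vanishes for the process with the bounded, path dependent intensities $a_m=r_me^{-\Delta_m}$. Finally, the Donsker--Varadhan formula \cite[Proposition 1.4.2]{DE} states that
\[
\min_\Pi\Big\{\Ent(\Pi|\nu)+\int V(0)\,d\Pi\Big\}=-\log\int e^{-V(0)}\,d\nu ,
\]
and the right side equals $-\log\E e^{-F(Z)}$.

(b) Take $G=\mathbf 1_A$. Along $\bar Z$ the drift of $M$ is $\sum_m(a_m-r_m)(M_m-M)$, which is at most $\beta M$. Gronwall's inequality gives $\E M(S)\le e^{\beta S}\,\E M(0)$. \qed

\appendix

\section{Proof of Theorem \ref{thm:eig}}

Put $\lambda^*\doteq\sup_v\{\gamma v-J(v,p)\}$, which is finite by Proposition \ref{prop:J}(b). Since $J(\cdot,p)$ is convex and lower semicontinuous, it suffices to show that $L^{-d}\mu_{L,q}(\gamma)\to\lambda^*$.

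Let $X$ be the sum of $H_L(i)-H_0(i)$ over the torus. The matrix $e^{L\mathcal G_\gamma}$ is nonnegative and has spectral radius $e^{L\mu_{L,q}(\gamma)}$. This radius is at most the largest row sum and at least each diagonal entry. Hence, for every state $H^*$ and integer $k$,
\begin{equation}\label{eq:perron}
e^{\gamma kL^d}\,\P_{H^*}(H_L=H^*+k)\le e^{L\mu_{L,q}(\gamma)}\le\max_{H_0}\E_{H_0}e^{\gamma X}.
\end{equation}

\emph{Upper estimate.} Take maximizing initial states, normalized by $H_0(0)=0$, and rescale with $N=L$ and $T=1$. From any subsequence we can extract a further one along which $h^L(0)$ converges. The proof of Lemma \ref{lem:tight} applies to the periodic process. So does the proof of \eqref{eq:upper} for cubes $B\subset(0,1)^d$, by the property isolated in Step 1 of Section \ref{sec:upper}.

Let $B$ increase to $(0,1)^d$. The local upper bound then holds with rate $\int_{[0,1]^{d+1}}J(Dh)$, and with rate $\infty$ unless $h(t,x+e_k)=h(t,x)+p_k$ for all $k$. When the rate is finite, $\partial_th$ is integrable by Proposition \ref{prop:J}(b). Moreover
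\[
L^{-d-1}X=\int_{[0,1]^d}\big(h^L(1,x)-h^L(0,x)\big)\,dx
\]
is a continuous function of the path. Comparison with the Poisson clocks gives $\E e^{2\gamma X}\le e^{CL^{d+1}}$. Cover $\cK_M$ by finitely many small neighborhoods, use the Cauchy--Schwarz inequality outside their union, and let $M\to\infty$. We obtain
\[
\limsup L^{-d-1}\log\E e^{\gamma X}\le\sup_h\int_{[0,1]^{d+1}}\big[\gamma\,\partial_th-J(Dh)\big]\le\lambda^* .
\]
The last step is Jensen's inequality, since $\nabla h$ has mean $p$.

\emph{Lower estimate.} Fix $v$ with $(v,p)\in\cO$, and let $k=\lfloor vL\rfloor$ and $\Phi(t,x)=(kt+q\cdot x)/L$. The construction in Proposition \ref{prop:real} is local. It uses only that $\Phi\pm\delta\chi$ is $\delta$-regular, and that on each cube $Q$ the function $\Phi$ is within $1$ of the translated plane followed by $H^Q$. Both facts hold here for large $L$, with $\xi=(v,p)$.

We can therefore carry out the construction on the torus during $[0,L]$, with a periodic schedule. It produces a version of the periodic chain that starts at $H^*(i)=\lfloor q\cdot i/L\rfloor$, ends at $H^*+k$, and has cost at most $(J(v,p)+\eps+o(1))L^{d+1}$. By \eqref{eq:force} and \eqref{eq:perron},
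\[
\liminf L^{-d}\mu_{L,q}(\gamma)\ge\gamma v-J(v,p).
\]
By Proposition \ref{prop:J}, the supremum of the right side over these $v$ is $\lambda^*$. \qed

\section{Proof of Theorem \ref{thm:TASEP}}

\emph{Step 1. A conformal map.}
For $\rho\in(0,1)$ let $\Theta(w)=\rho\log w+(1-\rho)\log(1+w)$ and $s_0=\rho\log\rho+(1-\rho)\log(1-\rho)$. On the upper half plane, $\Theta$ is a Schwarz--Christoffel map. Its image is the strip $\{0<\im z<\pi\}$ slit along the half line $\{s+\mathrm i\pi\rho:s\le s_0\}$.

By reflection, $\Theta$ has a holomorphic inverse $W_\rho$ on $\{|\im z|<\pi\rho\}$, which is positive on the real axis and extends continuously to the closed strip. It depends continuously on $\rho$. As $\operatorname{Re}z\to-\infty$ we have $W_\rho(z)\to0$, and as $\operatorname{Re}z\to+\infty$ we have $W_\rho(z)\sim e^z$.

Let $w_0(s)=W_\rho(s+\mathrm i\pi\rho)$. For $s\le s_0$ this point lies in $[-\rho,0)$. For $s>s_0$ it lies in the upper half plane, and $\rho\arg w_0+(1-\rho)\arg(1+w_0)=\pi\rho$. This says that the triangle with vertices $-1,0,w_0$ has angle $\rho\theta$ at $-1$ and angle $(1-\rho)\theta$ at $0$, for some $\theta\in(0,\pi)$. The law of sines gives
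\begin{equation}\label{eq:triangle}
s=s_\rho(\theta),\qquad\im w_0=\theta\,v_\rho(\theta),\qquad\arg(1+w_0)=\rho\theta .
\end{equation}
Since $\Theta$ is injective, $s_\rho$ is an increasing bijection from $(0,\pi)$ onto $(s_0,\infty)$.

\medskip\noindent\emph{Step 2. An eigenvector.}
Consider $n$ particles on a ring of $L$ sites, with $0<n<L$. By reflection we may suppose that they jump to the right. A state is a list $x_1<\dots<x_n<x_1+L$, identified with $(x_2,\dots,x_n,x_1+L)$. For $s\in\R$ and $1\le j\le n$ put
\[
\alpha_j=\frac{2\pi}{L}\Big(j-\frac{n+1}2\Big),\qquad w_j=W_{n/L}(s+\mathrm i\alpha_j),\qquad z_j=1+w_j,\qquad y_j=w_j/z_j .
\]
Let $\gamma=\gamma_L(s)\doteq n^{-1}\sum_j\log z_j$ and $E_L(s)\doteq\sum_jw_j$. Both are real, by symmetry under conjugation. The equations $\Theta(w_j)=s+\mathrm i\alpha_j$ give $z_j^Ly_j^n=(-1)^{n-1}e^{Ls}$, and their sum gives $\prod_jy_j=e^{L(s-\gamma)}$.

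For $x\in\Z^n$ define
\[
u(x)\doteq e^{-\gamma(x_1+\dots+x_n)}\det\big[z_j^{x_k}y_j^k\big]_{j,k=1}^n .
\]
The two identities above and a cyclic permutation of the columns show that $u(x_2,\dots,x_n,x_1+L)=u(x)$. Expanding the determinant gives
\[
\sum_{k=1}^n\big[e^\gamma u(x+e_k)-u(x)\big]=E_L(s)\,u(x).
\]
Suppose that $x_{k+1}=x_k+1$. The $k$th term of the sum is then a multiple of a determinant whose $k$th column is $z_j^{x_k}(z_j-1)y_j^k=z_j^{x_k+1}y_j^{k+1}$. This equals the next column, so the term vanishes. By the cyclic symmetry the same holds for $k=n$ when $x_1+L=x_n+1$. Thus blocked jumps contribute nothing, and $\mathcal G_\gamma u=E_L(s)u$.

As $s\to\infty$ we have $y_j\to1$ and $e^{-\gamma}z_j\to e^{\mathrm i\alpha_j}$. Therefore
\[
u(x)\to\det\big[e^{\mathrm i\alpha_jx_k}\big]=\prod_{k<l}2\mathrm i\sin\frac{\pi(x_l-x_k)}L .
\]
So for large $s$ the real part of a constant multiple of $u$ is a strictly positive eigenvector, and
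\begin{equation}\label{eq:bethe}
\mu_{L,n}(\gamma_L(s))=E_L(s).
\end{equation}
The matrix $\mathcal G_\gamma$ is irreducible, so its Perron eigenvalue is simple and real analytic in $\gamma$. Both sides of \eqref{eq:bethe} are thus real analytic in $s$, and the identity holds for all $s\in\R$.

\medskip\noindent\emph{Step 3. The limit.}
Let $n/L\to\rho$ with $s$ fixed. Since $|w_j|^{n/L}|1+w_j|^{1-n/L}=e^s$, the numbers $w_j$ and $\log z_j$ stay bounded. The Riemann sums $\gamma_L(s)$ and $L^{-1}E_L(s)$ therefore converge to
\[
\gamma(s)\doteq\frac1{2\pi\rho}\int_{-\pi\rho}^{\pi\rho}\log\big(1+W_\rho(s+\mathrm i\alpha)\big)\,d\alpha,\qquad
E(s)\doteq\frac1{2\pi}\int_{-\pi\rho}^{\pi\rho}W_\rho(s+\mathrm i\alpha)\,d\alpha .
\]
The functions $L^{-1}\mu_{L,n}$ are convex, so the convergence in Theorem \ref{thm:eig} is locally uniform. By \eqref{eq:bethe}, $\lambda(\gamma(s),\rho)=E(s)$.

Cauchy's theorem gives $\gamma'(s)=(\pi\rho)^{-1}\arg(1+w_0)$ and $E'(s)=\pi^{-1}\im w_0$. Both functions tend to $0$ as $s\to-\infty$, and so they vanish for $s\le s_0$. For $s=s_\rho(\theta)$, \eqref{eq:triangle} gives $\gamma'(s)=\theta/\pi$ and $E'(s)=\theta v_\rho(\theta)/\pi$. Hence $\gamma(s)$ increases from $0$ to $\infty$ on $(s_0,\infty)$, and
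\[
\gamma(s)=\frac1\pi\int_0^\theta\big(s_\rho(\theta)-s_\rho(u)\big)\,du,\qquad\partial_\gamma\lambda(\gamma(s),\rho)=v_\rho(\theta).
\]
Substituting $w=W_\rho(s+\mathrm i\alpha)$ in the definition of $E$, we also get
\[
E(s)=\frac1{2\pi\mathrm i}\int_{\bar w_0}^{w_0}\Big(1-\frac{1-\rho}{1+w}\Big)\,dw=\frac\theta\pi\big(v_\rho(\theta)-\rho(1-\rho)\big).
\]

By convexity of $\lambda$, the function $v_\rho$ is nondecreasing. It is analytic, with limits $\rho(1-\rho)$ at $0$ and $\infty$ at $\pi$, so it is strictly increasing. For $\gamma\le0$, Proposition \ref{prop:J}(a) gives $\lambda(\gamma,\rho)=\sup_{v\ge0}\{\gamma v-J(v,\rho)\}=0$.

We can now evaluate the Legendre transform in Theorem \ref{thm:eig}. It is infinite for $v<0$ and zero for $0\le v\le\rho(1-\rho)$. For $v=v_\rho(\theta)$ the supremum is attained at $\gamma(s_\rho(\theta))$, and it equals $v\gamma(s)-E(s)$ with $s=s_\rho(\theta)$. This is the stated formula. \qed

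\end{document}
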